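\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}

\newcommand{\CM}{{\mathbb C}}
\newcommand{\EM}{{\mathbb E}}
\newcommand{\PM}{{\mathbb P}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\Rr}{{\mathcal R}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\bX}{{\mathbf X}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\TR}{{\rm Tr}\,}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\Var}{{\rm Var}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{The Density of States of the Lattice Anderson Model with a Weak Complex Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the eigenvalue distribution of the Anderson model with a weak complex random potential on $\ZM^d$, for every $d\ge2$. If $\lambda$ is the coupling constant, the eigenvalues fill a band of width of order $\lambda^2$ with constant density. For an imaginary potential, this proves on the lattice the mean-field prediction of Izyumov and Simons. The result holds on scales smaller than the width of the band by a power of $\lambda$, uniformly in the volume, for a large class of single-site distributions. The proof combines a Wegner estimate for the singular values of complex symmetric matrices with an approximate Hamilton--Jacobi equation for the regularized determinant. For circular Gaussian potentials we also obtain a lower bound on the logarithmic potential that is valid at every coupling.
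\end{abstract}

\section{Introduction: Complex Potentials and the Distribution of Decay Rates}

A random potential with nonzero imaginary part describes a medium that absorbs waves at some places and amplifies them at others. Operators of this kind also govern the magnetization of spins diffusing in an inhomogeneous magnetic field. Their eigenvalues are complex, and the imaginary parts give the rates at which the modes grow or decay. The first quantity to be determined is therefore the density of eigenvalues in the plane. Izyumov and Simons \cite{IS} (see also \cite{MS}) studied it for a continuum operator with a weak imaginary random potential. In the self-consistent Born approximation, they found that the eigenvalues fill a thin band around the real axis, and that the density is constant inside this band.

On the lattice the prediction takes the following form. Consider the operator
\begin{equation}\label{model}
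H\psi(x)=\sum_{y:|y-x|=1}\psi(y)+\lambda v_x\psi(x),\qquad x\in\ZM^d,
\end{equation}
where the $v_x$ are independent, identically distributed, purely imaginary random variables with mean zero and $\EM|v_x|^2=1$. Let $n(E)$ be the density of states at $\lambda=0$. For small $\lambda$, the number of eigenvalues per site and per unit area near $z$ should be
\begin{equation}\label{pred}
\frac1{4\pi\lambda^2}\quad\mbox{if }\ |\im z|<2\pi\lambda^2n(\re z),
\end{equation}
and negligible otherwise. In particular, the rates of the modes with a given energy should be uniformly distributed on an interval.

To our knowledge, (\ref{pred}) has not been proved before in any dimension. In one dimension, Goldsheid and Khoruzhenko \cite{GK} expressed the density of states through the Lyapunov exponent. Davies \cite{Da} studied the spectrum as a set, and Cuenin and Merz \cite{CM} bounded individual eigenvalues for decaying random potentials. Sj\"ostrand \cite{Sj} proved Weyl laws for non-selfadjoint operators with small random potentials. In that setting the limiting distribution is fixed by the unperturbed symbol, whereas the band in (\ref{pred}) is created by the disorder. The closest results concern mean-field models, in which the potential is replaced by a full random matrix or by a free random variable. These were solved by Khoruzhenko \cite{Kh}, Ho and Zhong \cite{HZ}, and Hall and Ho \cite{HH}.

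There are two difficulties in passing from mean-field models to (\ref{model}). First, the width $\lambda^2$ of the band is the inverse of the scattering time. At this scale the disorder cannot be treated as a small perturbation of the free resolvent. Second, the eigenvalues of a non-normal matrix can be sensitive to arbitrarily small singular values of $H-z$. Their total contribution to $\log|\det(H-z)|$ has to be bounded by $o(\lambda^2)$ per site, however large the volume is.

We prove (\ref{pred}) for all $d\ge2$, and we extend it in three ways. The potential may have correlated real and imaginary parts, the hopping term may be any real symmetric finite-range operator with non-flat Fermi surfaces, and the formula holds on discs much smaller than the width of the band.

We use Girko's hermitization \cite{Gi}. The small singular values are controlled by the method behind the Wegner estimate \cite{We}: we isolate one random variable with Kre\u{\i}n's formula, in the form given by Bellissard, Hislop and Stolz \cite[Lemma 2]{BHS}, and average an imaginary part of the resolvent. This works because $H$ equals its transpose, a symmetry that is also essential in \cite{Sj}. At the scale $\lambda^2$, we show that the regularized determinant nearly satisfies a first-order equation. Such equations hold exactly in free probability, where they were introduced by Driver, Hall and Kemp \cite{DHK} and used in \cite{HZ,HH}. To bound the error we adapt an idea that Black, Drogin and Hern\'andez \cite{BDH} developed for the selfadjoint Anderson model, namely to derive concentration of the resolvent from the noncommutative Khintchine inequality and the curvature of the Fermi surface.

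\subsection{Plan of the Article}

In section \ref{sec:results} we state the asymptotics of the determinant, Theorem \ref{th:det}, and deduce from it the local and global laws for the eigenvalues. Theorem \ref{th:det} is proved in section \ref{sec:proof}. Section \ref{sec:appl} contains an application to amplified modes, a bound valid at all couplings, and comments on the hypotheses. The estimates on the free operator are proved in the appendix.

\section{The Main Results}\label{sec:results}

Let $d\ge2$ and let $J:\ZM^d\to\RM$ be even and finitely supported. We consider
$$H=H_0+\lambda V,\qquad H_0\psi(x)=\sum_yJ(x-y)\psi(y),\qquad V\psi(x)=v_x\psi(x).$$
The $v_x$ are independent copies of a complex random variable $v$ with the following properties.
\begin{itemize}
\item[(V1)] All moments of $v$ are finite, $\EM v=0$, $\EM|v|^2=1$, and $\sigma^2:=\EM(\im v)^2>0$.
\item[(V2)] There are $M<\infty$ and $\alpha\in(0,1]$ such that $\PM(|v-\zeta|\le r)\le Mr^\alpha$ for all $\zeta\in\CM$ and $r>0$.
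\end{itemize}
Condition (V2) holds if $v$ has a bounded density in the plane, on a line, or on a circle. We put
$$b=\EM(\re v\,\im v),\qquad \tau=\EM v^2=1-2\sigma^2+2ib.$$

Let $\varepsilon(k)=\sum_xJ(x)e^{ik\cdot x}$ be the dispersion relation. We call an energy $E$ \emph{regular} if the Fermi surface $\Sigma_E=\{k:\varepsilon(k)=E\}$ is nonempty, $\nabla\varepsilon$ does not vanish on it, and no nonempty open piece of it lies in a hyperplane. Let $\Rr$ be the interior of the set of regular energies. For the operator (\ref{model}) we check in the appendix that
\begin{equation}\label{regular}
\Rr=(-2d,2d)\setminus\{2d-4j:\ 0<j<d\}.
\end{equation}
The free density of states measure $\nu$ is the image under $\varepsilon$ of the normalized Lebesgue measure on $[-\pi,\pi)^d$. On $\Rr$ it has a smooth positive density $n$. We define
$$u(z)=\int\log|e-z|^2\,d\nu(e),\qquad a(E)=\pi n(E),\qquad h(E)={\rm p.v.}\!\int\frac{d\nu(e)}{e-E}.$$

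Let $H_L$ be the restriction of $H$ to a cube of side $L$, with either simple or periodic boundary conditions. We write $N=L^d$, and denote the eigenvalues of $H_L$, with algebraic multiplicity, by $z_1,\dots,z_N$.

\subsection{The Logarithmic Potential}

The eigenvalues are encoded in the function
$$U_L(z)=\frac1N\log|\det(H_L-z)|^2.$$
For $E\in\Rr$, with $a=a(E)$ and $h=h(E)$, we define
\begin{align}
\Psi_E(z)={}&u(E)-2h(\re z-E)+\lambda^2\big(a^2-(1-2\sigma^2)h^2\big)\nonumber\\
&+2\max_{|m|\le a}\big\{m(\im z+2\lambda^2bh)-\lambda^2\sigma^2m^2\big\}.\label{Psi}
\end{align}

\begin{theo}\label{th:det}
Assume (V1) and (V2), and let $I\subset\Rr$ be compact. There are $\kappa,\lambda_0>0$ and $C<\infty$ such that
$$\big(\EM\,|U_L(z)-\Psi_E(z)|^2\big)^{1/2}\le C\lambda^{2+\kappa}$$
for all $0<\lambda\le\lambda_0$, $L\ge\lambda^{-3}$, $E\in I$ and $|z-E|\le\lambda^{3/2}$.
\end{theo}

There is no upper bound on $L$. The theorem and its consequences therefore apply when the thermodynamic limit is taken before the limit $\lambda\to0$.

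\subsection{The Local and Global Laws}

Let $dA$ denote Lebesgue measure in the plane. For $E\in\Rr$ define the strip
$$S_E=\big\{z:\ |\im z+2\lambda^2b\,h(E)|\le2\pi\sigma^2\lambda^2n(E)\big\}.$$

\begin{theo}\label{th:local}
In the setting of Theorem \ref{th:det}, every $\varphi\in C^2(\CM)$ supported in the disc $|z-E|\le\lambda^{3/2}$ satisfies
$$\bigg(\EM\,\Big|\frac1N\sum_j\varphi(z_j)-\frac1{4\pi\sigma^2\lambda^2}\int_{S_E}\varphi\,dA\Big|^2\bigg)^{1/2}\le C\lambda^{2+\kappa}\|\Delta\varphi\|_{L^1}.$$
\end{theo}

\pf We have $N^{-1}\sum_j\varphi(z_j)=(4\pi)^{-1}\int\Delta\varphi\,U_L\,dA$. Put $y=\im z+2\lambda^2bh$. The last term of (\ref{Psi}) equals $y^2/(2\sigma^2\lambda^2)$ on $S_E$, and $2a|y|-2a^2\sigma^2\lambda^2$ outside $S_E$. It is continuously differentiable, and the other terms are affine in $z$. Hence $\Delta\Psi_E=(\sigma\lambda)^{-2}\chi_{S_E}$ as a distribution. The claim follows from Theorem \ref{th:det} and Minkowski's inequality.
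\epf

For a bump function of radius $r$ inside the strip, the main term is of order $r^2/\lambda^2$, while $\|\Delta\varphi\|_{L^1}$ does not depend on $r$. Thus Theorem \ref{th:local} gives the density on all scales $r\gg\lambda^{2+\kappa/2}$.

\begin{coro}\label{co:global}
Let $\mu_{\lambda,L}$ be the empirical measure of the points $(\re z_j,\lambda^{-2}\im z_j)$. Let $\mu$ be the measure with constant density $(4\pi\sigma^2)^{-1}$ on
$$\big\{(E,y)\in\Rr\times\RM:\ |y+2b\,h(E)|\le2\pi\sigma^2n(E)\big\}.$$
For every $\varphi\in C_c^\infty(\Rr\times\RM)$ there is $\kappa>0$ such that the $L^2(\PM)$ norm of $\int\varphi\,d\mu_{\lambda,L}-\int\varphi\,d\mu$ is $O(\lambda^\kappa)$, uniformly in $L\ge\lambda^{-3}$. If $\nu(\Rr)=1$, as is the case for (\ref{model}), then $\mu_{\lambda,L}\to\mu$ weakly in probability as $\lambda\to0$, uniformly in $L\ge\lambda^{-3}$.
\end{coro}

\pf Choose $\chi\in C_c^\infty(\RM)$ with $\sum_{k\in\ZM}\chi(\cdot-k)=1$, and put
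$$\varphi_k(z)=\varphi(\re z,\lambda^{-2}\im z)\,\chi(\lambda^{-2}\re z-k).$$
Only $O(\lambda^{-2})$ of these functions are nonzero. Each is supported within distance $O(\lambda^2)$ of $E_k=k\lambda^2$, and $\|\Delta\varphi_k\|_{L^1}=O(1)$. We apply Theorem \ref{th:local} at $E_k$ and sum over $k$. The errors add up to $O(\lambda^\kappa)$. Since $n$ and $h$ are smooth on $\Rr$, the main terms add up to $\int\varphi\,d\mu+O(\lambda^2)$. Finally, $\mu$ has total mass $\nu(\Rr)$. If this mass is one, vague convergence on $\Rr\times\RM$ implies weak convergence.
\epf

For an imaginary potential we have $\sigma=1$ and $b=0$, and Corollary \ref{co:global} is the prediction (\ref{pred}). In general the width of the band depends only on the imaginary part of the potential. A correlation between the real and imaginary parts moves the band away from the real axis.

\section{The Asymptotics of the Determinant}\label{sec:proof}

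For $t\ge0$ and $\eta>0$, let $X$ be the restriction of $H_0+\sqrt t\,V-z$ to the cube, and put
\begin{equation}\label{F}
F_L(t,z,\eta)=\frac1N\,\EM\log\det(X^*X+\eta^2).
\end{equation}
We first compute $F_L(\lambda^2,z,\eta)$ for $\eta$ slightly smaller than $\lambda^2$, by following its evolution in $t$. We then remove $\eta$. Throughout, $\lambda$ is sufficiently small, and constants depend only on $J$, $I$ and the law of $v$.

\subsection{Hermitization and Kre\u{\i}n's Formula}

Let $X=A+W$, where $A=A^T$ is an $N\times N$ complex matrix and $W$ is diagonal with entries $W_x$. On $\CM^2\otimes\CM^N$ we define
$$\bX=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\qquad G=(\bX-i\eta)^{-1}.$$
We write $G(x,y)$ for the $2\times2$ block of $G$ at the sites $x,y$. Note that $\|G\|\le1/\eta$ and $|\det(\bX-i\eta)|=\det(X^*X+\eta^2)$.

\begin{lemma}\label{le:krein}
For each $x$ there are $\zeta\in\CM$ and $\gamma\ge\eta$, not depending on $W_x$, such that, with $q=(|W_x-\zeta|^2+\gamma^2)^{1/2}$,
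\begin{equation}\label{pg}
G(x,x)=\begin{pmatrix}ip_x&\overline{g_x}\\g_x&ip_x\end{pmatrix},\qquad p_x=\frac\gamma{q^2},\qquad g_x=\frac{\overline{W_x-\zeta}}{q^2}.
\end{equation}
Moreover $\|G(x,x)\|=1/q$, and $f=\log\det(X^*X+\eta^2)$ satisfies
\begin{equation}\label{der}
\frac{\partial f}{\partial\eta}=2\sum_xp_x,\qquad\frac{\partial f}{\partial W_x}=g_x,\qquad\frac{\partial g_x}{\partial W_x}=-g_x^2,\qquad\frac{\partial g_x}{\partial\overline{W_x}}=p_x^2.
\end{equation}
\end{lemma}

\pf From $G=(\bX+i\eta)(\bX^2+\eta^2)^{-1}$ we obtain
$$G=\begin{pmatrix}i\eta(XX^*+\eta^2)^{-1}&X(X^*X+\eta^2)^{-1}\\X^*(XX^*+\eta^2)^{-1}&i\eta(X^*X+\eta^2)^{-1}\end{pmatrix}.$$
The off-diagonal blocks are adjoint to each other. Since $X=X^T$, the positive matrices $XX^*$ and $X^*X$ are complex conjugates. The two diagonal blocks therefore have the same diagonal entries. This gives the form of $G(x,x)$, with $p_x>0$, and the formula for $\partial_\eta f$. Inverting,
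\begin{equation}\label{inv}
G(x,x)^{-1}=\frac1{p_x^2+|g_x|^2}\begin{pmatrix}-ip_x&\overline{g_x}\\g_x&-ip_x\end{pmatrix}.
\end{equation}
Let $\bX'$ be the restriction of $\bX$ to the sites other than $x$, and let $Y$ be the block of $\bX$ coupling $x$ to these sites. Neither depends on $W_x$. Kre\u{\i}n's formula, or equivalently the Schur complement formula, gives
$$G(x,x)^{-1}=\bX(x,x)-i\eta-Y^*(\bX'-i\eta)^{-1}Y.$$
The imaginary part of the right side is at most $-\eta$. Comparison with (\ref{inv}) yields
$$G(x,x)^{-1}=\begin{pmatrix}-i\gamma&W_x-\zeta\\\overline{W_x-\zeta}&-i\gamma\end{pmatrix},$$
with $\gamma$ and $\zeta$ as stated. This matrix is $q$ times a unitary, and (\ref{pg}) follows. Finally,
$$|\det(\bX-i\eta)|=q^2\,|\det(\bX'-i\eta)|,$$
so $f-\log q^2$ does not depend on $W_x$. Differentiation gives the rest of (\ref{der}).
\epf

The next lemma is the Wegner estimate for the singular values.

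\begin{lemma}\label{le:wegner}
If $W=\lambda V$ and (V2) holds, then $\EM\,p_x\le3M\lambda^{-\alpha}\eta^{\alpha-1}$.
\end{lemma}

\pf Condition on all variables except $v_x$. By (\ref{pg}), the conditional expectation of $p_x$ is
$$\int_0^\infty\frac{2\gamma r}{(r^2+\gamma^2)^2}\,\PM(|\lambda v-\zeta|\le r)\,dr\le M\lambda^{-\alpha}\gamma^{\alpha-1}\int_0^\infty\frac{2s^{1+\alpha}}{(1+s^2)^2}\,ds.$$
Since $s^{1+\alpha}\le s+s^2$, the last integral is at most $1+\pi/2<3$. Now use $\gamma\ge\eta$ and $\alpha\le1$.
\epf

\begin{lemma}\label{le:volume}
For $0<\eta\le1$ and any choice of boundary conditions on the two cubes,
$$|F_L(t,z,\eta)-F_{L'}(t,z,\eta)|\le C\Big(\frac1L+\frac1{L'}\Big)\log\frac2\eta.$$
\end{lemma}

\pf Let $Y$ be Hermitian of rank $r$. Adding $Y$ to $\bX$ multiplies $|\det(\bX-i\eta)|$ by $|\det(1+GY)|\le(1+\|Y\|/\eta)^r$. The same bound holds for the inverse factor, by exchanging $\bX$ and $\bX+Y$. A change of boundary conditions is a perturbation of bounded norm and of rank $O(N/L)$. Cutting the cube of side $LL'$ into cubes of side $L$ is a perturbation of bounded norm and of rank $O((LL')^d/L)$. Thus $F_L$ differs from $F_{LL'}$ by $O(L^{-1}\log(2/\eta))$, and similarly for $F_{L'}$.
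\epf

\subsection{Concentration of the Resolvent}

By Lemma \ref{le:volume} we may work in one convenient volume. In this subsection and the next, the operators act on the torus of side $\ell=\lceil\lambda^{-5}\rceil$, and we write $F=F_\ell$. Fix a compact neighborhood $I'\subset\Rr$ of $I$. The following lemma is proved in the appendix.

\begin{lemma}\label{le:free}
There is $\beta\in(0,1]$ such that, for $E\in I'$ and $\lambda^2\le\omega\le2$, the operator $K=((H_0-E)^2+\omega^2)^{-1/2}$ on the torus satisfies
$$K(0,0)\le C|\log\lambda|,\qquad\|K\|_{\ell^{4/3}\to\ell^4}\le C\lambda^{-1+\beta/(4d)}|\log\lambda|.$$
\end{lemma}

We put $\delta=\beta/(24d)\le1/48$ and consider the region
$$\Dd=\big\{(t,z,\eta):\ 0\le t\le\lambda^2,\ \re z\in I',\ |\im z|\le1,\ \lambda^{2+\delta}\le\eta\le1\big\}.$$

\begin{lemma}\label{le:apriori}
Uniformly on $\Dd$, and for every integer $k\ge1$,
\begin{equation}\label{moments}
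\EM\|G(0,0)\|^k\le C_k\lambda^{-3k\delta},
\end{equation}
\begin{equation}\label{variance}
\Var(p_0)+\Var(g_0)\le C\lambda^\delta.
\end{equation}
\end{lemma}

\pf Write $\bX=\bX_0+\bV$, where $\bX_0$ and $\bV=\sum_x\bV_x$ are the hermitizations of $H_0-z$ and $\sqrt t\,V$, and $\bV_x$ is the contribution of the site $x$. Put
$$w=\max(\eta,\lambda^{2-\delta}),\qquad R=(\bX_0^2+w^2)^{-1/4}.$$
Then $R^2=1\otimes K$, with $K$ as in Lemma \ref{le:free} for $E=\re z$ and $\omega^2=w^2+(\im z)^2$. Also $\|R^2\|\le1/w$, and $R(\bX_0-iw)R$ is unitary.

We first show that $R\bV R$ is small. The matrices $B_x=R\bV_xR$ are independent, centered and Hermitian. Let $v_*=\max_x|v_x|$. The block $R^2(x,x)$ is the scalar $K(0,0)$, so
$$\sum_xB_x^2\le t\,v_*^2\,K(0,0)\,R^2\le C\lambda^\delta|\log\lambda|\,v_*^2.$$
The noncommutative Khintchine inequality \cite{LP} states that, for fixed Hermitian matrices $B_x$ and independent uniform signs $\epsilon_x$,
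$$\EM\,\TR\Big(\sum_x\epsilon_xB_x\Big)^{2k}\le C_k\,\TR\Big(\sum_xB_x^2\Big)^k,$$
with $C_k$ independent of the dimension. By symmetrization, and since $\EM v_*^{2k}\le C_k\ell^d$,
$$\EM\|R\bV R\|^{2k}\le C_k\ell^{2d}\big(\lambda^\delta|\log\lambda|\big)^k.$$
Let $\Omega$ be the event that $\|R\bV R\|\le1/2$ and $v_*\le\lambda^{-\delta}$. Since $\ell$ grows only as a power of $1/\lambda$, Markov's inequality shows that $\PM(\Omega^c)$ is smaller than any power of $\lambda$. Because $\|G\|\le\lambda^{-3}$, the event $\Omega^c$ is negligible in all expectations below.

On $\Omega$, the operator $R(\bX-iw)R$ is within $1/2$ of a unitary. Hence $G_w=(\bX-iw)^{-1}$ has the form $RB_wR$ with $\|B_w\|\le2$. With $\theta=i(\eta-w)$, the resolvent identity gives
$$G=G_w+\theta G_w^2+\theta^2G_wGG_w.$$
Using $|\theta|\le w$, $\|R\|^2\le1/w$ and $\|G\|\le1/\eta$, we find
\begin{equation}\label{RBR}
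G=RBR,\qquad\|B\|\le6+4w/\eta\le10\lambda^{-2\delta}.
\end{equation}
In particular $\|G(0,0)\|\le\|B\|K(0,0)$ on $\Omega$, which proves (\ref{moments}). Next, $\|K^{1/2}\|_{\ell^2\to\ell^4}^2=\|K\|_{\ell^{4/3}\to\ell^4}$. Applying (\ref{RBR}) to $G$ and $G^*$, we obtain on $\Omega$
\begin{align}
\sum_y\big(\|G(y,0)\|^4+\|G(0,y)\|^4\big)&\le C\|K\|_{\ell^{4/3}\to\ell^4}^2\|B\|^4K(0,0)^2\nonumber\\
&\le C\lambda^{-2+4\delta}|\log\lambda|^4.\label{four}
\end{align}

Let $G^y$ be the resolvent obtained by replacing $v_y$ with an independent copy $v_y'$. The resolvent identity gives
$$\|G(0,0)-G^y(0,0)\|\le\lambda|v_y-v_y'|\,\|G(0,y)\|\,\|G^y(y,0)\|.$$
By the Efron--Stein inequality, the left side of (\ref{variance}) is at most
$$C\lambda^2\sum_y\EM\Big[|v_y-v_y'|^2\big(\|G(0,y)\|^4+\|G^y(y,0)\|^4\big)\Big].$$
In the second term we exchange $v_y$ and $v_y'$, which turns $G^y$ into $G$. Averaging over $v_y'$ then replaces $|v_y-v_y'|^2$ by $1+|v_y|^2$, which is at most $2\lambda^{-2\delta}$ on $\Omega$. By (\ref{four}), the total is $O(\lambda^{2\delta}|\log\lambda|^4)$.
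\epf

\subsection{The Hamilton--Jacobi Equation}

By (\ref{der}) and translation invariance,
$$p_F:=\tfrac12\partial_\eta F=\EM p_0,\qquad g_F:=-\partial_zF=\EM g_0,$$
where $\partial_z=\frac12(\partial_{\re z}-i\partial_{\im z})$. The function $F$ is continuous for $t\ge0$, $\eta>0$, and continuously differentiable for $t,\eta>0$. The functions $p_F$ and $g_F$ are continuous up to $t=0$.

\begin{lemma}\label{le:hj}
On $\Dd$, for $t>0$,
$$\big|\partial_tF-p_F^2+\re(\tau g_F^2)\big|\le C\lambda^\delta.$$
\end{lemma}

\pf For $0\le s\le1$, let $p(s),g(s),q(s)$ be the quantities of Lemma \ref{le:krein} at the site $0$ when the potential there is $s\sqrt t\,v_0$. Their values at $s=0$ are independent of $v_0$. By (\ref{der}),
$$\partial_tF=t^{-1/2}\,\re\EM[v_0g(1)],\qquad g'(s)=\sqrt t\,\big(\overline{v_0}\,p(s)^2-v_0\,g(s)^2\big).$$
Since $\EM[v_0g(0)]=0$, it follows that
\begin{equation}\label{dt}
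\partial_tF=\re\int_0^1\EM\big[|v_0|^2p(s)^2-v_0^2g(s)^2\big]\,ds.
\end{equation}
Let $Q=\max_s1/q(s)$. By (\ref{pg}), the derivatives of $p(s)^2$ and $g(s)^2$ are bounded by $C\lambda|v_0|Q^3$. We have $|q(s)-q(1)|\le\lambda|v_0|$ and $1/q(1)=\|G(0,0)\|$. Thus $Q\le2\|G(0,0)\|$ unless $2\lambda|v_0|\,\|G(0,0)\|>1$. By (\ref{moments}), the latter event has probability smaller than any power of $\lambda$, and in any case $Q\le1/\eta$. Therefore $\EM Q^6\le C\lambda^{-18\delta}$.

We now replace $s$ by $0$ in (\ref{dt}), use independence to take the expectation over $v_0$, and then replace $0$ by $1$. Each replacement costs $O(\lambda^{1-9\delta})$, by the Schwarz inequality. This gives
$$\partial_tF=\EM p_0^2-\re(\tau\,\EM g_0^2)+O(\lambda^{1-9\delta}).$$
The lemma follows from (\ref{variance}).
\epf

We compare $F$ with an explicit solution of the limiting equation. Fix $E\in I$, put $a=a(E)>0$ and $h=h(E)$, and define
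\begin{align*}
\Psi(t,z,\eta)={}&u(E)-2h(\re z-E)+t\big(a^2-(1-2\sigma^2)h^2\big)\\
&+2\max_{|m|\le a}\Big\{\eta\sqrt{a^2-m^2}+m(\im z+2tbh)-t\sigma^2m^2\Big\}.
\end{align*}
Thus $\Psi(\lambda^2,z,0)=\Psi_E(z)$, and $\Psi$ is Lipschitz in $\eta\ge0$ with constant $2a$. For $\eta>0$ the expression in braces has negative second derivative in $m$, and infinite slope at $m=\pm a$. It therefore has a unique maximizer $m\in(-a,a)$, which depends smoothly on $(t,z,\eta)$. At this maximizer,
$$p_\Psi:=\tfrac12\partial_\eta\Psi=\sqrt{a^2-m^2},\qquad g_\Psi:=-\partial_z\Psi=h+im.$$
Recalling that $\tau=1-2\sigma^2+2ib$, we obtain
\begin{equation}\label{exact}
\partial_t\Psi=a^2-(1-2\sigma^2)h^2+4bhm-2\sigma^2m^2=p_\Psi^2-\re(\tau g_\Psi^2).
\end{equation}

\begin{lemma}\label{le:compare}
If $|z-E|\le\lambda^{3/2}$ and $\lambda^{2+\delta}\le\eta\le\lambda^{3/2}$, then
$$|F(\lambda^2,z,\eta)-\Psi(\lambda^2,z,\eta)|\le C\lambda^{2+\delta}.$$
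\end{lemma}

\pf Let $D=F-\Psi$. By Lemma \ref{le:hj} and (\ref{exact}), on $\Dd$ we have
$$\partial_tD=\tfrac12(p_F+p_\Psi)\,\partial_\eta D+\re\big[\tau(g_F+g_\Psi)\,\partial_zD\big]+O(\lambda^\delta).$$
Starting from the given point at $t=\lambda^2$, we solve backward in time the equations
$$\dot\eta=-\tfrac12(p_F+p_\Psi),\qquad\dot z=-\tfrac12\tau(g_F+g_\Psi).$$
The right sides are continuous, so a local solution exists. As $t$ decreases, $\eta$ increases. By (\ref{moments}) the speed is $O(\lambda^{-3\delta})$ as long as the curve is in $\Dd$, so the total displacement is $O(\lambda^{2-3\delta})$. Hence the curve remains in $\Dd$ and extends to $t=0$. Its endpoint $(z_*,\eta_*)$ satisfies $|z_*-E|+\eta_*\le3\lambda^{3/2}$. Along the curve $dD/dt=O(\lambda^\delta)$, and therefore
$$D(\lambda^2,z,\eta)=D(0,z_*,\eta_*)+O(\lambda^{2+\delta}).$$

Put $r=((\im z_*)^2+\eta_*^2)^{1/2}$. For periodic boundary conditions, $F_{L'}(0,z_*,\eta_*)$ is a Riemann sum which converges to $u(\re z_*+ir)$ as $L'\to\infty$. By Lemma \ref{le:volume},
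$$F(0,z_*,\eta_*)=u(\re z_*+ir)+O(\lambda^4).$$
Since $n$ is smooth on $\Rr$, the function $u$ on the upper half-plane is smooth up to $\Rr$. Its horizontal and vertical derivatives at $E$ are $-2h$ and $2a$. Thus
$$u(\re z_*+ir)=u(E)-2h(\re z_*-E)+2ar+O(\lambda^3).$$
The first three terms on the right add up to $\Psi(0,z_*,\eta_*)$. Hence $D(0,z_*,\eta_*)=O(\lambda^3)$.
\epf

\subsection{Proof of Theorem \ref{th:det}}

We return to a cube of side $L\ge\lambda^{-3}$ and write $F_L(\eta)=F_L(\lambda^2,z,\eta)$. Let $\eta_1=\lambda^{2+\delta}$. Lemmas \ref{le:volume} and \ref{le:compare}, with the Lipschitz bound on $\Psi$, give
\begin{equation}\label{twoscales}
F_L(\eta)=\Psi_E(z)+O(\eta_1)\qquad\mbox{for }\eta_1\le\eta\le2\eta_1.
\end{equation}
If $s_1,\dots,s_N$ are the singular values of $H_L-z$, then
$$T(\eta):=\eta F_L'(\eta)=\frac2N\,\EM\sum_j\frac{\eta^2}{s_j^2+\eta^2}$$
is nondecreasing. By (\ref{twoscales}),
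$$T(\eta_1)\log2\le F_L(2\eta_1)-F_L(\eta_1)\le C\eta_1.$$
On the other hand, (\ref{der}) and Lemma \ref{le:wegner} give $T(\eta)\le6M(\eta/\lambda)^\alpha$ for all $\eta>0$. We use the second bound below $\eta_2=\lambda\eta_1^{1/\alpha}$ and the first one above it. By monotone convergence,
$$0\le F_L(\eta_1)-\EM U_L(z)=\int_0^{\eta_1}T(\eta)\frac{d\eta}\eta\le\frac{6M}\alpha\,\eta_1+C\eta_1\log\frac{\eta_1}{\eta_2}.$$
Together with (\ref{twoscales}), this shows that
\begin{equation}\label{mean}
|\EM U_L(z)-\Psi_E(z)|\le C\lambda^{2+\delta}|\log\lambda|.
\end{equation}
In particular $\det(H_L-z)\neq0$ almost surely.

It remains to bound the variance. The determinant is affine in each $v_x$. Given the other variables, $NU_L(z)$ is therefore either constant, or a constant plus $\log|v_x-\zeta|^2$ for some $\zeta\in\CM$. The triangle inequality gives
$$\Big|\log\frac{|v-\zeta|}{1+|\zeta|}\Big|\le\log(1+|v|)+\log\Big(1+\frac1{|v-\zeta|}\Big).$$
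By (V1) and (V2), the second moment of the right side is bounded uniformly in $\zeta$. The conditional variances of $NU_L(z)$ are thus uniformly bounded, and the Efron--Stein inequality yields
$$\Var\,U_L(z)\le C/N\le C\lambda^6.$$
With (\ref{mean}), this proves the theorem for $\kappa=\delta/2$.
\epf

\section{Applications and Related Results}\label{sec:appl}

\subsection{The Proportion of Amplified Modes}

Consider the nearest-neighbor model with $b=0$, and add a uniform absorption $-i\lambda^2y$ with $y\ge0$. A mode grows under the evolution $e^{-isH_L-s\lambda^2y}$ exactly when $\im z_j>\lambda^2y$. Since the measure $\mu$ of Corollary \ref{co:global} is absolutely continuous, we obtain the following formula.

\begin{coro}
As $\lambda\to0$, in probability and uniformly in $L\ge\lambda^{-3}$,
$$\frac1N\#\{j:\ \im z_j>\lambda^2y\}\longrightarrow\frac1{4\pi\sigma^2}\int\big(2\pi\sigma^2n(E)-y\big)_+\,dE.$$
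\end{coro}

A positive fraction of the modes is therefore amplified in this limit if and only if $y<2\pi\sigma^2\sup n$. For $d=2$ the free density of states is unbounded, so this happens for every $y$.

\subsection{A Bound at Every Coupling}

For a circular Gaussian potential, the error in Lemma \ref{le:hj} has a sign. This gives an inequality which needs neither weak disorder nor a lattice. The argument is a sum rule of the kind introduced by Guerra \cite{Gu} for spin glasses.

\begin{theo}\label{th:gauss}
Let $A=A^T$ be any complex $N\times N$ matrix. Let $V$ be diagonal, with independent standard circular complex Gaussian entries. For all $\lambda>0$ and $z\in\CM$,
$$\frac1N\EM\log|\det(A+\lambda V-z)|^2\ge\sup_{\eta>0}\Big\{\frac1N\log\det\big((A-z)^*(A-z)+\eta^2\big)-\frac{\eta^2}{\lambda^2}\Big\}.$$
\end{theo}

\pf Define $F$ by (\ref{F}) with $X=A+\sqrt t\,V-z$. The heat equation and (\ref{der}) give $\partial_tF=N^{-1}\sum_x\EM p_x^2$. Fix $\eta_0,\eta_1>0$ and let $\eta(t)=\eta_1+\eta_0(1-t/\lambda^2)$. Then
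$$\frac d{dt}F(t,z,\eta(t))=\frac1N\sum_x\EM\Big(p_x-\frac{\eta_0}{\lambda^2}\Big)^2-\frac{\eta_0^2}{\lambda^4}\ge-\frac{\eta_0^2}{\lambda^4}.$$
Integrate over $[0,\lambda^2]$ and let $\eta_1\downarrow0$.
\epf

The right side is the logarithmic potential of the Brown measure of $A$ plus a free circular element of variance $\lambda^2$, as computed in \cite{HZ,Zh}. In the order given by logarithmic potentials, diagonal noise thus spreads the eigenvalues of a complex symmetric matrix at least as much as free noise does.

\subsection{Comments on the Hypotheses}

The condition $d\ge2$ enters through the second bound of Lemma \ref{le:free}. Without the gain $\lambda^{\beta/(4d)}$, the argument would not show that the variance in (\ref{variance}) is small. Condition (V2) is used only to remove $\eta$ and to bound the variance of $U_L$. Lemma \ref{le:compare} therefore holds for discrete distributions as well, but we do not obtain the eigenvalue distribution in that case. The symmetry $H=H^T$ is needed in Lemma \ref{le:krein}, so magnetic fields and asymmetric hopping are not covered. Finally, our results concern the bulk of the eigenvalues. They do not describe the rare eigenvalues outside the band, whose density is studied heuristically in \cite{IS,MS}.

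\section{Appendix: Estimates for the Free Operator}

We first prove Lemma \ref{le:free}. Let $I''\subset\Rr$ be a compact neighborhood of $I'$. For $e\in I''$ and $x\in\ZM^d$, put
$$n_x(e)=(2\pi)^{-d}\int_{\Sigma_e}e^{ik\cdot x}\,\frac{dS(k)}{|\nabla\varepsilon(k)|}.$$
We claim that, for some $\beta\in(0,1]$ and uniformly in $e\in I''$,
\begin{equation}\label{decay}
|n_x(e)|\le C(1+|x|)^{-\beta}.
\end{equation}
We use the following form of van der Corput's lemma \cite[Chapter VIII, Proposition 5]{St}. Suppose that a partial derivative of order $m\ge1$ of a smooth real function $\phi$ is bounded away from zero on the support of a smooth, compactly supported function $\psi$. Then $\int e^{is\phi}\psi=O(s^{-1/m})$. The constant is uniform as long as the lower bound, the support, the $C^{m+1}$ norm of $\phi$ and the $C^1$ norm of $\psi$ are controlled.

Near a point of $\Sigma_{e_0}$, the surfaces $\Sigma_e$ are graphs $k=k(y,e)$, $y\in\RM^{d-1}$, analytic in $(y,e)$. Let $\theta$ be a unit vector. Since $e_0$ is regular, the analytic function $y\mapsto\theta\cdot k(y,e_0)$ is not constant. One of its derivatives of positive order is therefore nonzero at the given point, and it stays away from zero for nearby $(y,e,\theta)$. The unit sphere and $\varepsilon^{-1}(I'')$ are compact, so a partition of unity gives (\ref{decay}).

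Let $K_\infty(x)$ be the Fourier coefficients of $((\varepsilon(k)-E)^2+\omega^2)^{-1/2}$. Choose a smooth function $\chi$ supported in $I''$ and equal to one near $I'$. The part of the symbol cut off by $1-\chi(\varepsilon(k))$ is smooth uniformly in $E$ and $\omega$, so its coefficients decay rapidly. The remaining part contributes
$$\int\frac{\chi(e)\,n_x(e)}{((e-E)^2+\omega^2)^{1/2}}\,de.$$
By (\ref{decay}) and $\omega\ge\lambda^2$, we conclude that
\begin{equation}\label{kernel}
|K_\infty(x)|\le C|\log\lambda|\,(1+|x|)^{-\beta}.
\end{equation}
The symbol also extends analytically to $|\im k|\le c\,\omega$, where it is $O(1/\omega)$. Hence $|K_\infty(x)|\le C\omega^{-1}e^{-c\omega|x|}$. On the torus,
$$K(x,0)=\sum_{j\in\ZM^d}K_\infty(x+\ell j).$$
Since $\omega\ell\ge\lambda^{-3}$, the terms other than the one nearest to the origin add up to less than any power of $\lambda$. Thus $K(x,0)$ also satisfies (\ref{kernel}), with $|x|$ the distance on the torus. This gives the first bound of the lemma.

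For the second bound, write $K=K_1+K_2$, where $K_1$ is convolution with the part of the kernel in $|x|\le\lambda^{-1/(2d)}$. Then
$$\|K_1\|_{\ell^{4/3}\to\ell^4}\le\|K_1\|_{\ell^2\to\ell^2}\le C\lambda^{-1/2}|\log\lambda|.$$
Since $\|K\|_{\ell^2\to\ell^2}\le1/\omega$, we also have
$$\|K_2\|_{\ell^2\to\ell^2}\le C\lambda^{-2},\qquad\|K_2\|_{\ell^1\to\ell^\infty}\le C\lambda^{\beta/(2d)}|\log\lambda|.$$
The Riesz--Thorin theorem bounds $\|K_2\|_{\ell^{4/3}\to\ell^4}$ by the geometric mean of these two norms. This completes the proof of Lemma \ref{le:free}.

It remains to verify (\ref{regular}). Here $\varepsilon(k)=2\sum_j\cos k_j$, with range $[-2d,2d]$ and critical values $2d-4j$, $0\le j\le d$. Suppose that $E$ is not a critical value and that an open piece of $\Sigma_E$ lies in a hyperplane. After relabeling, the hyperplane is $k_d=c+\theta\cdot k'$ with $k'\in\RM^{d-1}$. By analytic continuation,
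$$\cos(c+\theta\cdot k')+\sum_{j<d}\cos k_j=E/2\qquad\mbox{for all }k'\in\RM^{d-1}.$$
By linear independence of the exponentials, each coordinate vector of $\RM^{d-1}$ must equal $\pm\theta$. This forces $d=2$, and comparison of the constant terms then gives $E=0$. But $0$ is a critical value for $d=2$, a contradiction.

\end{document}
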